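\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\begin{document}

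\title[Desingularization of plurisubharmonic germs]
{Desingularization of plurisubharmonic germs in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32U25; Secondary 32S45, 14C20.}
\keywords{Plurisubharmonic functions, Lelong numbers, modifications, multiplier ideal sheaves, minimal singular metrics, Zariski decompositions.}

\begin{abstract}
We show that a plurisubharmonic germ in any number of variables becomes, on a suitable smooth modification, the potential of a normal crossing $\R$-divisor plus a plurisubharmonic function with arbitrarily small Lelong numbers. This was known in dimension two. The same holds along a fiber of any projective morphism of complex spaces. As an application, we obtain Zariski decompositions up to an arbitrarily small error.
\end{abstract}

\maketitle

\section{Introduction}
We study how far the singularities of a plurisubharmonic function can be simplified by modifications. For a minimal singular metric on a big line bundle, this is the problem of Zariski decomposition. Nakayama \cite{N} found big line bundles with no Zariski decomposition on any modification, and Koike \cite{K} computed their minimal singular metrics. The local weight is
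\[
\log\max_{(\alpha,\beta)\in H}|x_1|^{2\alpha}|x_2|^{2\beta}+O(1),
\]
where $H$ is an arc of a conic, and no modification makes this singularity divisorial. Our main result is that the non-divisorial part of \emph{every} plurisubharmonic singularity can be made as small as we like.

The general statement (Theorem \ref{main}) concerns infinite families and needs some terminology, so we state here the case of one function. We normalize $dd^c$ by $dd^c\log|f|^2=[\dv f]$, and denote Lelong numbers by $\nu$.

\begin{theorem}\label{germ}
Let $u\not\equiv-\infty$ be a plurisubharmonic germ at $0\in\C^n$, and let $\ve>0$. There is a projective modification $\pi\colon Y\to U$ of a neighborhood of $0$, with $Y$ smooth, such that
\[
dd^c(u\circ\pi)=[N]+R .
\]
Here $N$ is an effective $\R$-divisor with simple normal crossing support, and $R$ is a closed positive current with $\nu(R,y)<\ve$ for all $y\in Y$.
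\end{theorem}

\begin{theorem}\label{relative}
Let $X\to S$ be a projective morphism of complex spaces with $X$ smooth, let $s\in S$, and let $T$ be a closed positive $(1,1)$-current on $X$. For every $\ve>0$ there is, over a neighborhood of $s$, a smooth projective modification $\pi\colon Y\to X$ with $\pi^*T=[N]+R$ as in Theorem \ref{germ}.
\end{theorem}

Theorem \ref{germ} is the case $X=S$. Theorem \ref{relative} also covers germs on singular spaces, degenerations of projective manifolds, and projective manifolds themselves. Minimal singular metrics are treated in Corollary \ref{zariski}.

In dimension two, these results are due to Favre and Jonsson \cite[Theorem 7.1]{FJ} and Guedj \cite{G}, following work of Blel and Mimouni \cite{BM}. Dinew, Guedj and Zeriahi \cite[Section 5]{DGZ} asked whether such a desingularization exists in dimension $n\geq3$. The theorems above answer this locally on every complex manifold, and globally on Moishezon manifolds. We do not obtain a global modification of an arbitrary compact complex manifold. We also do not claim that $\pi$ is a composition of blow-ups with smooth centers, or an isomorphism where $u$ is bounded.

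On a surface, a blow-up never increases the largest Lelong number of $R$. This fails for $n\geq3$ (Example \ref{increase}). Nor is it enough to resolve Demailly's approximation $\cJ(ku)$ \cite{D}, since its error, of order $1/k$, is multiplied by the discrepancies of the resolution. Finally, a germ need not have the singularities of any current on a projective manifold (Example \ref{cluster}), so degree bounds are not available.

We use Jung's method of projection, in the spirit of \cite{AdJ,BP}. The induction is carried out for families of singularities that are totally bounded as functions on valuations. The main step is an approximate Jung--Abhyankar theorem (Proposition \ref{roots}): if certain resultants have nearly normal crossings, then every large cluster of roots follows a fractional power series. This yields a model with quotient singularities, which we resolve with small discrepancies. The valuative point of view, and the use of trees and Farey fractions, come from \cite{FJ,BFJ}. The transform $\vp^\sigma$ below is a valuative form of Kiselman's attenuation \cite{Ki}.

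The paper is organized as follows. In Section 2, we fix notation and resolve quotient singularities. In Section 3, we study the roots of divisors on a $\PP^1$-bundle. In Section 4, we construct the modification. Section 5 contains the applications to currents and minimal singular metrics, and Section 6 contains three examples.

\section{Preliminaries to analysis on modifications}

\subsection{Valuations and admissible sets}
By a \emph{variety} we mean an integral scheme projective over the local ring of a complex space. We also regard it as a germ of complex space along its closed fiber, and a \emph{point} is a point of this fiber. A \emph{model} $(Y,D)$ of a smooth variety $X$ is a projective birational morphism $Y\to X$, with $Y$ smooth, together with a simple normal crossing divisor $D$ containing the exceptional locus.

Let $A(v)=A_X(v)$ denote the log discrepancy of a divisorial, or more generally quasi-monomial, valuation $v$. We use the following standard facts \cite{L,JM}. If the center of $v$ contains $y$, then
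\begin{equation}\label{izumi}
v(g)\leq\ord_y(g)\,A(v)\qquad(0\neq g\in\mathcal O_{X,y}).
\end{equation}
Multiplier ideals satisfy
\begin{equation}\label{mult}
v(\cJ(\fa^c))\leq c\,v(\fa)\leq v(\cJ(\fa^c))+A(v).
\end{equation}
The restriction theorem says that $\cJ((\fa|_Z)^c)\subset\cJ(\fa^c)\cdot\mathcal O_Z$ for a submanifold $Z$ on which $\fa$ does not vanish identically.

\begin{definition}
Fix an ample line bundle $H$ on a smooth variety $X$. A \emph{weight} is a function $\vp(v)=c\,v(\fa)$ on valuations, where $c\in\Q_{>0}$ and $\fa\neq0$ is an ideal sheaf. It has \emph{degree} at most $d$ if $\fa\otimes H^k$ is globally generated for some $k\leq d/c$. A set of weights is \emph{admissible} if its degrees are bounded and it is totally bounded for the distance
\[
\sup_{v\ \mathrm{divisorial}}|\vp(v)-\vp'(v)|/A(v).
\]
For a point $y$ of a model $(Y,D)$, we put
\[
\res_y\vp=\vp(\ord_y)-\sum_{y\in E\subset D}\vp(\ord_E)\ \geq0,
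\]
where $E$ runs over the components of $D$.
\end{definition}

On the germ $(\C^n,0)$ the condition on degrees is empty. We regard effective $\Q$-divisors as weights. Note that an ideal with $\res_y<1$ for all $y$ becomes the ideal of a divisor supported on $D$.

\begin{lemma}\label{divisors}
Every admissible set lies in the closure of a countable admissible set of $\Q$-divisors, each $\Q$-linearly equivalent to a bounded multiple of $H$.
\end{lemma}
\begin{proof}
Let a finite-dimensional space $V$ generate $\fa\otimes H^k$. Choose $g_1,\dots,g_l\in V$ such that any $\dim V$ of them form a basis. For each $v$, we have $v(g_i)=v(\fa)$ with at most $\dim V$ exceptions, and $v(g_i)\leq C_VA(v)$ by \eqref{izumi}. Hence $(c/l)\sum\dv g_i$ tends to $c\,v(\fa)$ as $l\to\infty$. For each $j$, approximate a finite $1/j$-net in this way to within $1/j$.
\end{proof}

\subsection{Quotient singularities}
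\begin{definition}
Let $Y$ be a normal variety with a reduced divisor $D$. We call $(Y,D)$ \emph{almost toroidal} if each $y\in Y$ has an analytic chart identifying it with a point in the closed orbit of the toric variety of a simplicial cone, in such a way that the components of $D$ through $y$ correspond bijectively to all, or all but one, of the rays. The \emph{index} $i(y)$ is the multiplicity of the cone, that is, the order of the local fundamental group of the smooth locus.
\end{definition}

We need a resolution whose discrepancies grow more slowly than any power of the index. For earlier bounds on triangulations by short vectors, see \cite{BT}. Write $|w|=\sum|w_i|$.

\begin{lemma}\label{cone}
Given $n$ and $\gamma>0$, there is $i_0$ with the following property. Let $L\supsetneq\Z^l$, $l\leq n$, be a lattice in which the coordinate vectors are primitive. Then some face $\R^F_{\geq0}$ of the orthant has a projective triangulation, whose new rays are generated by points $w^j\in L$ in the relative interior of the face, such that:
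\begin{enumerate}
\item For $i\in F$, the coordinate $x_i$ is not integral on $L\cap\R^F$. If $m\in\Z_{\geq0}^F$ and $m\cdot x-x_i$ is integral on $L\cap\R^F$, then it is nonnegative at each $w^j$.
\item If $[L:\Z^l]>i_0$, there is $g>1$ such that $|w^j|\leq g^\gamma$ and the generators of each maximal cone have determinant at most $1/g$. Otherwise, $|w^j|\leq n$ and these determinants are less than $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For small index, take the star subdivision at a nonzero point of $L\cap[0,1)^l$, and let $F$ be its support.

Suppose that $i_0$ does not exist, and take counterexamples $L_k$ whose indices tend to infinity. We may assume that $L_k/\Z^l$ converges to a closed subgroup $G\subset(\R/\Z)^l$ in the Hausdorff distance. A character trivial on $G$ is close to $1$, hence trivial, on $L_k$ for large $k$. Thus $L_k/\Z^l\subset G$ and $\dim G>0$. Choose an integer vector $u$ in the Lie algebra of $G$ with the largest support $F$. Every point of $\Z^F+\R u$ is a limit of points of $L_k\cap\R^F$.

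Write $u=u_+-u_-$ with $u_\pm\geq0$ of disjoint supports and, say, $u_+\neq0$. Fix a large integer $J$. If $u_-=0$, take the star subdivision at $u/J$. Otherwise, take successive star subdivisions at $u_-+ju/J$ for $j=1,\dots,J-1$. In the latter case a maximal cone has either two consecutive new points among its generators, or is the join of the first or last new point with a facet containing $u_-$ or $u_+$, respectively. All determinants are therefore at most $|u|^2/J$. Put $g=J/(2|u|^2)$, with $J$ so large that $g^\gamma\geq2|u|$. Moving the new points to nearby points $w^j\in L_k\cap\R^F$ preserves the triangulation and its projectivity, and gives (2).

An integer linear form that is nonzero at $u$ takes the value $\pm1/2$ on the segment $[0,u]$, so it is not integral on $L_k\cap\R^F$ for large $k$. This gives the first part of (1). In a violation of the second part, $m$ is bounded, so $m\cdot x-x_i$ vanishes at $u$. It is then constant on $[u_-,u_+]$, and it is nonnegative at the end where $x_i=0$. Its value at $w^j$ is thus an integer greater than $-1$. So $L_k$ is not a counterexample.
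\end{proof}

\begin{proposition}\label{toric}
Let $(Y_0,D_0)$ be almost toroidal of dimension $n$, with indices at most $I$. For $\gamma>0$ there is a projective resolution $Y\to Y_0$, isomorphic outside $D_0$, such that the preimage $D$ of $D_0$ has simple normal crossings and
\[
A_{Y_0}(\ord_y)\leq C(n,\gamma)I^\gamma\qquad(y\in Y).
\]
\end{proposition}
\begin{proof}
Choose a point of maximal index and apply Lemma \ref{cone} to its cone. We first make the subdivision global.

Let $Z'$ be the component, through this point, of the intersection of the divisors in $D_0$ that correspond to rays in $F$. If these are all the rays in $F$, put $Z=Z'$. Otherwise, by (1), the orbit closure of $F$ lies in a codimension one component $Z$ of the locus in $Z'$ where the index exceeds its generic value. In both cases, $Z$ is the orbit closure of exactly one face in every chart that meets it.

Near a general point of $Z$, two charts lift to an equivariant isomorphism between their smooth covers. The boundary coordinates agree up to units. The coordinate of the extra ray in one chart, if there is one, is a series in monomials of the other chart, all having the character of its own extra coordinate. So the lattices agree, and by (1) the monomial valuations $w^j$ agree. The subdivision is the normalized blow-up of an ideal $\{f\mid w^j(f)\geq c_j\text{ for all }j\}$. This ideal is therefore globally defined, and its normalized blow-up is again almost toroidal.

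The index drops over $Z$, so the process ends by Noetherian induction. Let $a(y)$ be the maximum of $1$ and the numbers $A_{Y_0}(\ord_E)$ for boundary components $E\ni y$. As $A_{Y_0}$ is linear on each cone, the inequality $a(y)\,i(y)^\gamma\leq I^\gamma$ is preserved as long as the maximal index exceeds $i_0$. After that, $a(y)\,n^{i(y)}$ does not increase. At the end, $A_{Y_0}(\ord_y)\leq n\,a(y)\leq n^{i_0+1}I^\gamma$.
\end{proof}

We use this as follows. Suppose that an effective $\Q$-divisor $R$ on $Y_0$ has multiplicity at most $\tau$ on some smooth finite cover of a neighborhood of each point. Then $(Y_0,R/\tau)$ is log canonical, and hence
\begin{equation}\label{loss}
\ord_y(R)\leq C(n,\gamma)I^\gamma\tau\qquad(y\in Y).
\end{equation}

\section{Divisors on $\PP^1$-bundles}
In this section $B$ is a smooth variety of dimension $p=n-1\geq1$. We assume the induction hypothesis that every admissible set on $B$ has models on which all $\res_y$ are uniformly as small as we like.

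\subsection{Discs and resultants}
Let $\vp=\frac1m\dv f$ be a $\Q$-divisor on $B\times\PP^1$ of degree one on the fibers, and let $a_1,\dots,a_m$ be the roots of $f$ in the fiber coordinate. Let $w$ be a valuation on $B$, extended to an algebraic closure. For points $z,z'$ of the projective line over this field, $w(z-z')$ is computed in a standard chart in which both are integral, and is $0$ if there is none. The \emph{disc} $(z,y)$ of \emph{depth} $y$ is $\{z'\mid w(z-z')\geq y\}$. Its \emph{mass} $\mu_w(z,y)$ is the fraction of the roots that it contains; this is $1$ for $y\leq0$.

For quasi-monomial $w$ and $y\geq0$, the generic value on the disc is a quasi-monomial valuation with log discrepancy $A(w)+y$. Indeed, it becomes monomial on a finite cover on which $z$ is regular. The value of $\vp$ on it is
\begin{equation}\label{disc}
\begin{split}
\vp_w(z,y)&=\frac1m\min_k\bigl(w(\partial^kf(z))+ky\bigr)\\
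&=\vp^0_w+\frac1m\sum_i\min\bigl(w(z-a_i),y\bigr),
\end{split}
\end{equation}
where $\partial$ is the derivative along the fibers and $\vp_w^0$ is the value at depth $0$. This function of $y$ is concave, with left derivative $\mu_w(z,y)$. For $\sigma>0$ we put
\[
\vp_w^\sigma(z)=\sup_{y\geq0}\bigl(\vp_w(z,y)-\sigma y\bigr).
\]
Let $\sigma$ be rational and $l$ sufficiently divisible. By linear programming duality, $lm\,\vp^\sigma$ is the valuation of the ideal
\begin{equation}\label{att}
\bigl(\partial^{k_1}f\cdots\partial^{k_l}f\ \big|\ k_1+\dots+k_l\leq\sigma lm\bigr).
\end{equation}
The value of this weight on a disc $(z,y)$ is the same supremum, taken over $[0,y]$.

We now fix the following data.
\begin{itemize}
\item A number $\eta\leq1/8$ such that $1/\eta$ is an integer.
\item A countable admissible set $\cP$ of $\Q$-divisors of degree one on the fibers, whose horizontal components have coefficients at most $\eta/4$.
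\item A reduced horizontal divisor $\Gamma$ whose components $\Gamma_i$ have degrees $d_i\leq8/\eta$ on the fibers.
\end{itemize}
Put $\cP'=\cP\cup\{\Gamma_i/d_i\}$ and $s_*=13/\eta^2$. Constants in $O(\cdot)$ depend only on $n$ and $\eta$.

At a point $b$ of a model $(B',D')$ of $B$, take coordinates $x_1,\dots,x_p$ in which $D'$ has the components $E_j=\{x_j=0\}$, $j\leq r$. Put
\[
R_N=\C\{x_1^{1/N},\dots,x_p^{1/N}\}.
\]
We identify $w\in\R^p_{\geq0}$ with the monomial valuation $w(x_j)=w_j$ on these rings. Thus $\one=(1,\dots,1)$ is $\ord_b$. Vectors such as $\lambda$ and $\theta$ below are regarded as linear forms in $w$. We take a very general point of $\PP^1$ as $\infty$. Then all roots of members of $\cP'$ satisfy $w(a_i)\geq0$ for all $w$, because $f(\infty)$ has the same Newton polyhedron as the set of coefficients of $f$.

\begin{definition}
Given $\lambda\in\R^p_{>0}$, a homogeneous function $h(w)$ is \emph{$e$-flat} if $|h(w)-c\lambda(w)|\leq e|w|$ for some constant $c$ and all $w$.
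\end{definition}

Since $\lambda(w)\leq|w|\lambda(\one)$, we may take $c=h(\one)/\lambda(\one)$ at the cost of a factor $p+1$ in $e$.

\begin{proposition}\label{base}
For every small $\delta>0$ there are a model $(B',D')$ and numbers $\lambda(E)\geq\delta$, for $E\subset D'$, with the following properties at each point $b$. Put $\lambda_j=\lambda(E_j)$ for $j\leq r$, and $\lambda_j=\delta$ for $j>r$.
\begin{enumerate}
\item For $\vp\in\cP'$, the function $\vp^0_w$ is $O(\delta)$-flat, and $\vp^0_\one\leq\lambda(\one)$.
\item Let $U_w(z)$ be $\vp_w(z,s\lambda(w))$ with $\vp\in\cP'$ and $0\leq s\leq s_*$, or $\vp_w^\sigma(z)$ with $\vp\in\cP$ and $\eta/2\leq\sigma\leq1$. For the roots $a_i$ of any member of $\cP'$ and any $y\in\R$, the function
\[
w\longmapsto\frac1m\sum_i\min\bigl(U_w(a_i),y\lambda(w)\bigr)
\]
is $O(\delta)$-flat.
\item If $\mu_\one(z,y)\geq\eta/2$ for a member of $\cP$, then $y<s_*\lambda(\one)$.
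\item Each root of $\Gamma$ lies in some $R_d$ with $d\leq8/\eta$. Distinct roots $a,a'$ of $\Gamma$ satisfy $\one(a-a')<s_*\lambda(\one)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first construct an admissible set on $B$. For one $\vp\in\cP$, the valuation of a difference of distinct roots is bounded by that of a discriminant. Hence $\vp_w(z,y)\leq CA(w)+\eta y/4$. Using a finite $\eta/20$-net, we find $K$ such that
\[
\vp_w(z,y)\leq KA(w)+3\eta y/10\qquad\text{for all }\vp\in\cP.
\]
So the discs of mass at least $\eta/3$ have depth at most $30KA(w)/\eta$.

Let $U=v(\mathfrak b)/l$ be a weight on $B\times\PP^1$, where $\mathfrak b$ is generated by a linear system of degree $l$ on the fibers. Assume that $U_w$ is constant on discs of depth $K'A(w)$. For $\vp\in\cP'$ put
\[
\langle\vp,U\rangle(w)=\vp_w^0+\frac1m\sum_iU_w(a_i).
\]
This is a weight on $B$: it is $1/lm$ times the valuation of the ideal of resultants of $f$ with the members of the system. Its degree is bounded in terms of those of $\vp$ and $U$. If $b_1,\dots,b_l$ are the roots of a general member, then \eqref{disc} gives
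\[
\langle\vp,U\rangle(w)=U^0_w+\frac1l\sum_k\vp_w\bigl(b_k,K'A(w)\bigr).
\]
Thus the pairing is Lipschitz in $\vp$, as well as in $U$.

Let $\Lambda$ consist of the weights $\vp^0$ for $\vp\in\cP'$, the weights $h_\vp=\langle\vp,\vp^{\eta/3}\rangle$ for $\vp\in\cP$, and the discriminant of $\Gamma$. Let $\mathcal Q$ consist of $\Lambda$ and the weights $\langle\vp',\min(U,yh)\rangle$. Here $\vp'\in\cP'$, $h\in\Lambda$, $0\leq y\leq s_*+1$, the function $U$ is as in (2) with $h$ in place of $\lambda$, and all parameters are rational. The depth bound and the Lipschitz property show that $\Lambda$ is admissible, and then that $\mathcal Q$ is admissible. Each $F\in\mathcal Q$ is at most $C\sup\Lambda$, where $C=s_*+2$.

By the induction hypothesis, choose $(B',D')$ with $\res\leq\delta$ for all $F\in\mathcal Q$ and all $\min(F,sh)$, where $h\in\Lambda$ and $s\in[0,C]$. Put
\[
\lambda(E)=\delta+\sup_{h\in\Lambda}h(\ord_E).
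\]
At $b$, write $F_j=F(\ord_{E_j})$ for $j\leq r$. The bound for $\min(F,sh)$ implies
\begin{equation}\label{signs}
\min\Bigl(\sum_j(F_j-sh_j)_+,\ \sum_j(sh_j-F_j)_+\Bigr)\leq\delta .
\end{equation}
Choose $h\in\Lambda$ maximizing $\sum h_j$ up to $\delta$. For $F\in\Lambda$, take $s\in[0,1]$ with $|\sum(F_j-sh_j)|\leq\delta$. Then \eqref{signs} gives $\sum|F_j-sh_j|\leq3\delta$, and so $\lambda_j=h_j+O(\delta)$. The same argument with $s\in[0,C]$ now gives $F_j=s\lambda_j+O(\delta)$ for every $F\in\mathcal Q$. By \eqref{izumi}, $0\leq F(w)-\sum F_jw_j\leq\delta|w|$. Hence every $F\in\mathcal Q$ is $O(\delta)$-flat and $h=\lambda+O(\delta)|w|$. Also $F(\one)\leq\lambda(\one)$ for $F\in\Lambda$. This proves (1), and (2) for $y\leq s_*+1$.

If $\mu_w(z,y)\geq\eta/2$, then $\vp^{\eta/3}\geq\eta y/6$ at the roots in this disc, so $y\leq12h_\vp(w)/\eta^2$. This proves (3). It also shows that $U\leq(s_*+1)\lambda+O(\delta)|w|$, which gives the rest of (2).

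For small $\delta$, the coefficient ideals of the $\Gamma_i$ become principal on $B'$, and the discriminant of $\Gamma$ is supported on $D'$. So (4) follows from the classical Jung--Abhyankar theorem.
\end{proof}

\subsection{Truncated roots}
We work at a point $b$ of the model of Proposition \ref{base}. All errors $e$ below are at least $\delta$.

We shall use the following continuity principle. If $w_k\to w$, then a subsequence of any extensions of the $w_k$ converges, on a given finite set of algebraic elements, to an extension of $w$. All extensions of $w$ are conjugate. So a continuous expression in the valuations of finitely many algebraic elements is continuous in $w$, provided that it does not depend on the extension.

Call a family of sets $V(w)\subset\R$ \emph{$e$-rigid} if, for every $t>0$, the numbers $v/\lambda(w)$ with $v\in V(w)$ and $\lambda(w)\geq t|w|$ are covered by $O(1)$ intervals of length $O(e/t)$. Bounded unions and differences of rigid families are rigid.

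\begin{lemma}\label{rigid}
$(1)$ A continuous homogeneous function on $\R^p_{>0}$ with values in an $e$-rigid family is $O(e)$-flat.

$(2)$ Suppose that $\frac1m\sum_i\min(U_i(w),y\lambda(w))$ is $O(e)$-flat for all $y$. Let $V(w)$ be the set of numbers lying within $O(e)|w|$ of at least $\eta m/8$ of the $U_i(w)$. Then $V$ is $e$-rigid.
\end{lemma}
\begin{proof}
(1) On the segment from $w/|w|$ to $\one/p$ we have $\lambda\geq t$, where $t=\lambda(w)/(p|w|)$. Along it, the quotient of the function by $\lambda$ varies by $O(e/t)$.

(2) Put $\Theta_w(y)=\frac1m\sum\min(U_i(w)/\lambda(w),y)$. These functions differ from each other by $O(e/t)$ when $\lambda(w)\geq t|w|$. We have
\[
2\Theta_w(y)-\Theta_w(y+h)-\Theta_w(y-h)=\frac1m\sum_i\bigl(h-|U_i(w)/\lambda(w)-y|\bigr)_+ .
\]
Fix one such $w_0$, and let $h$ be a large multiple of $e/t$. If $y\lambda(w)\in V(w)$, comparing this identity for $w$ and $w_0$ shows that at least $\eta m/16$ of the numbers $U_i(w_0)/\lambda(w_0)$ lie within $h$ of $y$. Such $y$ are covered by $O(1)$ intervals of length $O(h)$.
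\end{proof}

\begin{definition}
Put $N_0=(8/\eta)!$. A \emph{truncated root} of $\vp\in\cP'$ with error $e$ is a pair $(a,s)$, with $a\in R_{N_0}$ and $0\leq s\leq s_*$, such that
\[
\mu_w\bigl(a,s\lambda(w)-e|w|\bigr)\geq\eta/8\qquad\text{for all }w.
\]
\end{definition}

\begin{lemma}\label{flat}
Let $(a,s)$ be a truncated root with small error $e$.
\begin{enumerate}
\item For every $\vp\in\cP'$ and $0\leq s'\leq s$, the function $\vp_w(a,s'\lambda(w))$ is $O(e)$-flat.
\item Let $(a',s')$ be a truncated root with error $e$ of any member of $\cP'$, with $s'\geq s$. If $\one(a-a')\geq s\lambda(\one)$, then $w(a-a')\geq s\lambda(w)-O(e)|w|$ for all $w$. Otherwise $a-a'$ is a unit times $x^\theta$, where $\theta=s''\lambda+O(e)$ for some $s''<s$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function in (1) is within $e|w|$ of $\vp_w(a_i,s'\lambda(w))$ for at least $\eta m/8$ roots $a_i$ of the divisor to which $(a,s)$ belongs. So (1) follows from Proposition \ref{base}(2) and Lemma \ref{rigid}.

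By (1), \eqref{disc} and Proposition \ref{base}(1), Lemma \ref{rigid}(2) applies to
\begin{equation}\label{dist}
U_i(w)=\min\bigl(w(a_i-a),s\lambda(w)\bigr)
\end{equation}
for the roots $a_i$ of any member of $\cP'$. Hence $\min(w(a'-a),s\lambda(w))$ is $O(e)$-flat. This gives the first case of (2). In the second case, put $s''=\one(a-a')/\lambda(\one)$ and let $x^\theta$ be the largest monomial dividing $a-a'$. Then $\theta_j\geq s''\lambda_j-O(e)$ and $|\theta|\leq s''\lambda(\one)$. So $\theta=s''\lambda+O(e)$, and $(a-a')/x^\theta$ has order $O(e)<1/N_0$. It is therefore a unit.
\end{proof}

The next proposition is the approximate Jung--Abhyankar theorem.

\begin{proposition}\label{roots}
Let $e>0$, and let $\delta$ be sufficiently small in terms of $n,\eta,e$. Suppose that $y\geq0$ and $\mu_\one(z_0,y)\geq\eta$ for some $\vp\in\cP$. Then $\vp$ has a truncated root $(a,s)$ with error $e$ such that $s\lambda(\one)=y$ and $\one(a-z_0)\geq y-e$.
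\end{proposition}
\begin{proof}
For $y=0$ take $(0,0)$. We prove the assertion, for all $e$, for discs of mass greater than $M=(19/20)^k$, by induction on $k$ until $M<\eta$. The case $k=0$ is empty. Assume the assertion for $M\geq\eta$, and put
\[
\sigma_0=\frac{3M}5,\quad\sigma_1=\frac{9M}{10},\quad\sigma_2=\frac{19M}{20},\quad c=\frac2{\sigma_1-\sigma_0}.
\]
Note that $c(M-\sigma_0)=8/3$. Let $\sigma_2<\mu_\one(z_0,y)\leq M$, and put $s=y/\lambda(\one)$. The subdiscs of $(z_0,y)$ of mass greater than $\sigma_0$ are nested, and we may take $z_0$ to be a root in the smallest one. Let $y_0\leq y$ be the largest depth at which the disc about $z_0$ has mass greater than $M$, or $0$ if there is none. Define $s_0$ and $\ell$ by $s_0\lambda(\one)=y_0$ and
\[
\ell\lambda(\one)=c\max_{y'\geq y_0}\bigl(\vp_\one(z_0,y')-\vp_\one(z_0,y_0)-\sigma_1(y'-y_0)\bigr).
\]

\emph{Step 1: a chart.}
Fix $\iota>0$, small in terms of $n$ and $\eta$, and a large integer $N_1$. By Dirichlet's theorem there is a multiple $N$ of $N_0N_1$, bounded in terms of $n,\eta,\iota,N_1$, such that $Ns_0\lambda$ and $N\ell\lambda$ are within $\iota$ of vectors $\theta,\beta\in\Z^p_{\geq0}$. By induction, take a truncated root $(a,s_0)$ for $(z_0,y_0)$ with error at most $\iota/N$. Substitute $x_j=u_j^N$. Until Step 5, $w$ denotes the weights of $u$, and $\lambda,y,y_0$ are multiplied by $N$.

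It suffices to achieve an error $O(1)$ in these units. If $y\leq|\theta|+1$, then $a$ itself does so. Assume $y>|\theta|+1$, and write
\[
f(a+u^\theta t)=u^\chi F(u,t)
\]
with $\chi$ maximal. Let $\psi=\frac1m\dv F$, and let $t_i$ and $t_0$ correspond to $a_i$ and $z_0$. Discs in the coordinate $t$ will be written $(t,\rho)$. By Lemma \ref{flat}(1), $\vp_w(a,\theta(w))$ is $O(\iota)$-flat. Hence $\chi/m$ is $O(\iota)$-flat and $w(F)/m=O(\iota)|w|$. In particular, $\psi$ has multiplicity $O(\iota)$ along the line $u=0$. By \eqref{izumi}, there is $C_1=O(1)$ such that $w(F)/m\leq C_1\iota|w|$ and, for $w\in\R^p_{>0}$ and $w(t)\geq0$,
\begin{equation}\label{center}
\psi_w(t,\rho)>C_1\iota(|w|+\rho)\ \Longrightarrow\ w(t-t')>0\text{ for some }t'\in\C .
\end{equation}

A disc of mass at least $\eta/8$ for $\one$ has at most $8/\eta$ conjugates. Since $N_0$ divides $N$, the Puiseux exponents of its center that are smaller than its depth are integers. It follows that $\one(t_0)\geq0$. Now \eqref{center} applies to $(t_0,1)$. After adding a constant multiple of $u^\theta$ to $a$, we may assume $\one(t_0)>0$, and hence $\one(t_0)\geq1$.

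\emph{Step 2: two flat functions.}
For $k=1,2$ and $w\in\R^p_{>0}$, put
\[
L_k(w)=\max\Bigl(C_1\iota|w|,\ \max_{w(t_i)>0}\psi_w^{\sigma_k}(t_i)\Bigr).
\]
By \eqref{center}, the condition $w(t_i)>0$ is both open and closed where $\psi_w^{\sigma_k}(t_i)>C_1\iota|w|$. So $L_k$ is continuous. If $L_k(w)>C_1\iota|w|$, the maximum is attained on a disc $(t_i,\rho)$ with $\rho>0$ and mass at least $\sigma_k$. At every root in this disc, $\vp_w^{\sigma_k}$ equals $L_k(w)+\chi(w)/m-\sigma_k\theta(w)$. By Proposition \ref{base}(2) and Lemma \ref{rigid}, $L_k$ is $O(\iota)$-flat.

For $w=\one$, the discs $(t_0,\rho)$ have mass at most $M$ when $\rho>O(\iota)$. By the integrality of exponents, all discs of mass greater than $\sigma_0$ in $\{\one(t)>0\}$ contain $t_0$. Hence $L_k(\one)=\psi_\one^{\sigma_k}(t_0)+O(\iota)$. So $cL_1(\one)=|\beta|+O(\iota)$ and $L_1(\one)-L_2(\one)\geq(\sigma_2-\sigma_1)(y-|\theta|)-O(\iota)$. Flatness gives, for all $w$,
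\begin{gather}
cL_1(w)=\beta(w)+O(\iota)|w|,\label{L1}\\
\theta(w)+\frac{L_1(w)-L_2(w)}{\sigma_2-\sigma_1}\geq s\lambda(w)-O(\iota)|w|.\label{L2}
\end{gather}

\emph{Step 3: a linear element of a multiplier ideal.}
Regard $\psi^{\sigma_0}$ as a weight by \eqref{att}. Let $\cJ$ be the multiplier ideal, at $(u,t)=(0,0)$, of
\[
c\,\psi^{\sigma_0}+\frac1{4p}\dv(u_1\cdots u_p).
\]
Restrict to the surface $Z$ lying over a general line through $u=0$, with parameter $\tau$. The numbers $\one(t_i)$ and $\one(t_i-t_j)$ are unchanged by this specialization. So there is $P\in\tau\C[\tau]$ lying in all discs of mass greater than $\sigma_0$ that are centered at the origin of $Z$.

Let $v=(t',\rho)$ be a divisorial valuation centered at this origin, with $v(\tau)=1$, and put $\rho_1=v(t-P)\leq\rho$. Then $A_Z(v)=1+\rho$, and $\psi^{\sigma_0}$ has the same value on $v$ as on the disc $(P,\rho_1)$. Therefore
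\[
c\,\psi^{\sigma_0}(v)\leq\min\bigl(\tfrac83\rho_1,\ |\beta|+2\rho_1\bigr)+O(\iota).
\]
The weight $\psi^{\sigma_0}$ is $O(\iota)$ along $\tau=0$ and vanishes along the other curves of $Z$. It follows that $(t-P)^2$ and $\tau^{|\beta|}(t-P)$ belong to the multiplier ideal on $Z$. By the restriction theorem, both extend to elements of $\cJ$. Weierstrass division of the second extension by the first gives
\[
g=g_0(u)+g_1(u)t\in\cJ,\qquad g_1|_Z=\tau^{|\beta|}.
\]

\emph{Step 4: the new center.}
Suppose that $L_1(w)>C_1\iota|w|$, and let $(t_i,\rho)$ be a disc on which it is attained. There $c\,\psi^{\sigma_0}\geq cL_1(w)+2\rho$. So \eqref{mult} and \eqref{L1} give
\begin{equation}\label{g}
\min\bigl(w(g(t_i)),\,w(g_1)+\rho\bigr)\geq\beta(w)+\rho-\Bigl(1-\frac1{8p}\Bigr)|w|.
\end{equation}
Hence $w(g_0)$ and $w(g_1)$ are at least $\beta(w)-(1-\frac1{8p})|w|$. By \eqref{L1}, this is also true when $L_1(w)=C_1\iota|w|$. Letting $w$ tend to the coordinate vectors, we see that $u^\beta$ divides $g_0$ and $g_1$. As $g_1$ has order at most $|\beta|$, it is $u^\beta$ times a unit. Thus
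\[
a'=a-u^\theta g_0/g_1
\]
is holomorphic in $u$.

By \eqref{g}, the disc $(a',\theta(w)+\rho-|w|)$ contains the disc corresponding to $(t_i,\rho)$, so its mass is at least $\sigma_1$. Moreover $L_2(w)\geq L_1(w)-(\sigma_2-\sigma_1)\rho$. By \eqref{L2}, its depth is at least $s\lambda(w)-2|w|$. If instead $L_1(w)=C_1\iota|w|$, then $L_1(w)=L_2(w)$. In that case \eqref{L2} shows that $(a',s\lambda(w)-2|w|)$ contains $(a,\theta(w)-|w|)$, which has mass at least $\eta/8$. For $w=\one$ we may take $t_i=t_0$ and $\rho\geq y-|\theta|$, so $\one(a'-z_0)\geq y-p$. The mass bounds extend to the boundary of the orthant by semicontinuity.

\emph{Step 5: descent.}
In the original units the error is $O(1/N)$, which is at most $e$ if $N_1$ is large. For each $w$ and each depth, the Galois group of $R_N$ over $R_1$ permutes the discs of mass at least $\eta/8$ with centers in $R_N$. There are at most $8/\eta$ of them, so the subgroup of $N_0$-th powers fixes each one. The average of $a'$ over this subgroup lies in $R_{N_0}$ and in the same discs as $a'$.
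\end{proof}

We next show that the truncated roots found at $\one$ account for the large clusters at every $w$. For $\vp\in\cP$, let $y^\sigma_w(z)$ be the largest $y$ with $\mu_w(z,y)\geq\sigma$, and put
\[
\varrho^\vp_w(z)=\frac1\eta\int_{3\eta}^{4\eta}y_w^\sigma(z)\,d\sigma .
\]

\begin{proposition}\label{cover}
Under the assumptions of Proposition \ref{roots}, each $\vp\in\cP$ has finitely many truncated roots $(a,s)$ with error $e$ and $s<s_*$ such that:
\begin{enumerate}
\item $\varrho^\vp_w(a)\geq s\lambda(w)-O(e)|w|$ for each of them and all $w$.
\item For every $w$ and $z$, one of them satisfies
\[
\min\bigl(w(z-a),s\lambda(w)\bigr)\geq\varrho^\vp_w(z)-O(e)|w|.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition \ref{roots} to the minimal discs of mass at least $\eta$ for $\one$. This gives at most $1/\eta$ truncated roots $(a,s_a)$. Put
\begin{gather*}
y_i=\max_a\min\bigl(w(a_i-a),s_a\lambda(w)\bigr),\\
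G(w)=\max_i\max_{y\geq y_i}\bigl(\vp_w(a_i,y)-\vp_w(a_i,y_i)-2\eta(y-y_i)\bigr).
\end{gather*}
Then $G$ is continuous and $G(\one)=O(e)$. If $G(w)>0$, then
\[
G(w)=\vp^{2\eta}_w(a_i)-\vp_w(a,y_i)+2\eta y_i
\]
for some $i$ and $a$. Both $\vp_w^{2\eta}$ and the function \eqref{dist} are constant on the roots in the maximizing disc, which has mass at least $2\eta$. So $\vp_w^{2\eta}(a_i)$ and $y_i$ lie in $e$-rigid families. The same is true of $\vp_w(a,y_i)$: by Lemma \ref{flat}(1), it equals $\Phi_a(y_i/\lambda(w))\lambda(w)+O(e)|w|$ for a $1$-Lipschitz function $\Phi_a$. By Lemma \ref{rigid}(1), $G(w)=O(e)|w|$.

Given $z$, take a root $a_i$ in the disc $(z,y_w^{3\eta}(z))$. The bound on $G$ yields an $a$ with
\begin{equation}\label{near}
\min\bigl(w(z-a),s_a\lambda(w)\bigr)\geq y_w^{3\eta}(z)-O(e)|w|.
\end{equation}
Now consider
\[
\frac1\eta\int_{3\eta}^{4\eta}\min\bigl(y_w^\sigma(a),s_a\lambda(w)\bigr)d\sigma .
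\]
It is $1/\eta$ times the difference of the values of $\max_{0\leq y\leq s_a\lambda(w)}(\vp_w(a,y)-\sigma y)$ at $\sigma=3\eta$ and $\sigma=4\eta$. By Lemma \ref{flat}(1), it equals $s\lambda(w)+O(e)|w|$ for some $0\leq s\leq s_a$. The pairs $(a,s)$ satisfy (1) by definition, and (2) by \eqref{near}.
\end{proof}

\section{Construction of modifications}

\begin{theorem}\label{main}
Let $\cP$ be an admissible set on a smooth variety $X$, and let $\ve>0$. There is a model $(Y,D)$ of $X$ such that $\res_y\vp\leq\ve$ for all $y\in Y$ and all $\vp\in\cP$.
\end{theorem}

The same bound then holds for all limits of members of $\cP$. The main part of the proof is the passage from $B$ to $B\times\PP^1$.

\subsection{A model with quotient singularities}
We keep the notation of Section 3, and put $Q=\eta^{-2}$. Let $\mathbb F$ be the set of nonnegative rationals with denominator at most $Q$. For $0<\theta\in\mathbb F$, let $\theta^-$ be its predecessor in $\mathbb F$, and let $\theta^*$ be the mediant of $\theta^-$ and $\theta$. The mediants divide $\R_{\geq0}$ into the Farey arcs. The arc of a fraction with denominator $q$ lies within $1/(qQ)$ of that fraction, and each mediant is at distance at least $1/(2Q^2)$ from $\mathbb F$. Put $\kappa=1/(10Q^2)$. We choose $e$ so small that all terms $O(e)$ below are less than $\kappa$, and then choose $\delta$ and $(B',D')$.

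Let $\cP_0\subset\cP$ be finite. Let $\varrho_w(z)$ be the maximum of the $\varrho_w^\vp(z)$ for $\vp\in\cP_0$, and of $\min(w(z-a),s_*\lambda(w))$ for the roots $a$ of $\Gamma$. For a component $E$ of $D'$, this defines $\varrho_{\ord_E}$ independently of $b$.

\begin{definition}
Let $0<\theta\in\mathbb F$. A disc $(z,\theta)$ over $\ord_E$ is \emph{selected} if $z$ can be taken with ramification index at most $Q$, and some $z'$ satisfies $\ord_E(z-z')>\theta^-$ and $\varrho_{\ord_E}(z')>\theta^*$.
\end{definition}

Here $z'$ may be taken to be a root. The Puiseux exponents of $z$ lie in $\mathbb F$, so the disc is obtained by truncating the series of $z'$ after the exponent $\theta^-$. In particular, the definition gives the same divisorial valuations globally and in an analytic neighborhood of $b$.

\begin{lemma}\label{list}
At each $b$ there is a finite set $\mathcal R$ of truncated roots $(a,s_a)$ with error $O(e)$, containing the roots of $\Gamma$ with $s_a=s_*$, such that:
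\begin{enumerate}
\item For each $a$ and $w$, some $z$ satisfies $\min(w(z-a),\varrho_w(z))\geq s_a\lambda(w)-O(e)|w|$.
\item For each $z$ and $w$, some $a$ satisfies $\min(w(z-a),s_a\lambda(w))\geq\varrho_w(z)-O(e)|w|$.
\item For $a\neq a'$, the difference $a-a'$ is a unit times $x^\theta$, where $\theta=s\lambda+O(e)$ and $s<\min(s_a,s_{a'})$.
\item Each $a$ lies in $\C\{x_1^{1/d},\dots,x_r^{1/d},x_{r+1},\dots,x_p\}$ for some $d\leq8/\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the roots of $\Gamma$, the truncated roots of Proposition \ref{cover} for $\vp\in\cP_0$, and their conjugates. Decreasing $s_a\lambda(\one)$ by $O(e)$ where necessary, we may assume that the disc $(a,s_a\lambda(\one))$ for $\one$ has mass at least $\eta/8$. Keep one truncated root for each minimal disc among these. By Proposition \ref{base}(4), the roots of $\Gamma$ are kept. Replace each $a$ by its average over the stabilizer of its disc, which has index $d\leq8/\eta$ in the Galois group of $R_{N_0}$. Now (1)--(3) follow from Lemma \ref{flat}(2).

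Let $j>r$, and let $g$ multiply $x_j^{1/N_0}$ by a root of unity. If $g$ moved the disc, then $a-ga$ would be a unit times $x^\theta$ with $\theta_j=O(e)$, hence $\theta_j=0$. This is impossible, because $x_j^{1/N_0}$ divides $a-ga$. This proves (4).
\end{proof}

For $a\in\mathcal R$ and $j\leq r$, let $\omega_j(a)$ be the largest $\theta$ such that $(a,\theta)$ is selected over $E_j$ and $\theta^*\leq s_a\lambda_j+\kappa$, or $0$ if there is none. By Lemma \ref{list}(2), the selected discs over $E_j$ are exactly the $(a,\theta)$ with $\theta\in\mathbb F$ and $0<\theta\leq\omega_j(a)$. By Lemma \ref{list}(1), $\theta\leq\omega_j(a)$ whenever $\theta^*<s_a\lambda_j-\kappa$. Hence
\begin{equation}\label{arc}
s_a\lambda_j\text{ lies within }\kappa\text{ of the Farey arc of }\omega_j(a).
\end{equation}

Order all pairs $(E,\theta)$ by their \emph{time} $\theta^*/\lambda(E)$, breaking ties once and for all. After each step in this order, let $\Theta\in\mathbb F^r$ record the last fractions treated for $E_1,\dots,E_r$. Thus $\Theta$ increases from $0$, one coordinate at a time. We call the coordinatewise minimum $\min(\Theta,\omega(a))$ the current \emph{wall} of $a$. The exponent $\theta$ of a difference $a-a'$ lies in $\mathbb F^r$ and is within $\kappa$ of $s\lambda$ in each coordinate. Therefore
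\begin{equation}\label{branch}
\theta\text{ is one of the values of }\Theta,\quad\text{and}\quad\theta\leq\omega(a),\ \theta\leq\omega(a').
\end{equation}

\begin{lemma}\label{model}
The selected valuations can be extracted in this order, giving a projective birational morphism $Y_0\to B'\times\PP^1$. Let $D_0$ be the union of the preimage of $D'$ and the strict transform of $\Gamma$. Then $(Y_0,D_0)$ is almost toroidal.
\end{lemma}
\begin{proof}
Near $b$, take $N$-th roots of $x_1,\dots,x_r$, with $N=(Q^2)!$, and let $G$ be the Galois group. We build a family of nodal curves inductively. At each stage, the section $a\in\mathcal R$ with current wall $\omega$ meets the fiber over $b$ at a smooth point, where
\[
t=(z-a)/x^\omega
\]
is a fiber coordinate. At the step $(E_j,\theta)$, blow up the ideal $(t,x_j^{\theta-\theta^-})$ at this point, for every $a$ with $\theta\leq\omega_j(a)$.

We must check that these instructions agree when $a$ and $a'$ pass through the same point. In that case the exponent of $a-a'$ is at least their common wall and differs from it. By \eqref{branch}, $\Theta$ has not yet reached this exponent. So both sections take the step, and they give the same ideal.

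The exceptional divisors of a step are disjoint and relatively anti-ample, and they are the selected valuations for $(E_j,\theta)$. So the step is the Proj of the algebra of valuation ideals of these valuations. It is therefore $G$-equivariant, and the quotients by $G$ glue.

Let $y$ be a point of the fiber over $b$ in the final family. It lies on a component with coordinate $(z-a)/x^\omega$; at a node, we take the component created later. Its stabilizer $G_y$ preserves this component, so it fixes $a$ modulo $x^\omega$. Let $a^\circ$ be the $G_y$-average of $a$. Near $y$, the family is simplicial toric in the coordinates $x^{1/N}$ and $z-a^\circ$, and $G_y$ acts through the torus. All toric divisors lie over $D'$, except possibly $z=a^\circ$. They belong to distinct global components, since they have distinct labels $(E,\theta)$. By \eqref{branch}, the sections in $\mathcal R$ are disjoint at the end. So if a root of $\Gamma$ passes through $y$, it is fixed by $G_y$, and we may take it as $a^\circ$.
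\end{proof}

\begin{lemma}\label{small}
The indices of $Y_0$ are at most $Q^{2n}$. For $\vp\in\cP_0$, the part of the pull-back of $\vp$ not supported on $D_0$ has multiplicity at most $C_n\eta$ on a smooth finite cover of a neighborhood of each point of $Y_0$. Here $C_n$ depends only on $n$.
\end{lemma}
\begin{proof}
Consider first a smooth point $t=t'\in\C$ of the fiber, where $t=(z-a)/x^\omega$. This loses nothing, since $\infty$ is general. Let $q_j$ be the denominator of $\omega_j$, and let $d$ be as in Lemma \ref{list}(4). Substituting $x_j=u_j^{dq_j}$ for $j\leq r$ gives a smooth finite cover, with coordinates $u_j$, $x_{r+1},\dots,x_p$ and $t-t'$. At the node between consecutive walls $\omega$ and $\omega'$, which differ in the $k$-th coordinate, use instead the toric cover with one more coordinate $u'$, given by
\[
x_j=u_j^{dq_j}\ \ (j\neq k),\qquad x_k=u_k^{dq_k}u'^{\,dq'},\qquad z-a=u'^{\,dq'\omega'_k}\prod_ju_j^{dq_j\omega_j},
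\]
where $q'$ is the denominator of $\omega'_k$. These covers have degree at most $(dQ)^n\leq Q^{2n}$, which bounds the index.

Each of the divisors $u_j=0$ and $u'=0$ is a disc $(a,y^i)$ over a valuation $w^i$, where $w^i$ is $dq$ times a coordinate vector, and $y^i$ is $dq$ times a fraction of denominator $q$. Let $s$ be the minimum of $s_a$ and a time at which the wall of $a$ is $\omega$; at a node, take the time of the passage from $\omega$ to $\omega'$. By \eqref{arc} and the definition of $\Theta$,
\begin{equation}\label{farey}
|y^i-s\lambda(w^i)|\leq dq\Bigl(\frac1{qQ}+\kappa\Bigr)\leq\frac{2d}Q\leq16\eta .
\end{equation}
Let $w$ be the sum of the $w^i$ and of the coordinate vectors with $j>r$, and put $\bar y=\sum y^i$. Lemma \ref{flat}(1) and \eqref{farey} give
\[
\vp_w(a,\bar y)-\sum_i\vp_{w^i}(a,y^i)\leq32n\eta+O(e).
\]
At a node, the left side is the multiplicity in question.

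At a smooth point we have $\bar y=\omega(w)$, and we must add
\[
\int_0^1\mu_w(a_1,\bar y+\rho)\,d\rho,\qquad a_1=a+t'x^\omega .
\]
Suppose that the integrand is at least $4\eta$ for some $\rho\geq\eta$. Then $\varrho_w(a_1)\geq\bar y+\rho$. By Lemma \ref{list}(2), there is $a'\in\mathcal R$ with
\[
w(a_1-a')>\omega(w),\qquad s_{a'}\lambda(w)\geq\bar y+\rho-O(e).
\]
If $a'\neq a$, the exponent of $a'-a$ is comparable with $\omega$ by \eqref{branch}, hence at least $\omega$. So in any case $(a'-a)/x^\omega$ is holomorphic, with value $t'$ at $b$. Thus the section $a'$ passes through our point in the final family, and $\omega(a')=\omega$. By \eqref{arc}, as in \eqref{farey}, $s_{a'}\lambda(w)\leq\bar y+16n\eta+O(e)$. Therefore $\rho\leq17n\eta$, and the integral is at most $(17n+4)\eta$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{step}
If Theorem \ref{main} holds for $B$, where $\dim B\geq1$, then it holds for $B\times\PP^1$.
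\end{proposition}
\begin{proof}
By Lemma \ref{divisors} and rescaling, we may start with a countable admissible set of $\Q$-divisors of degree at most one on the fibers. Fix $\eta$. By total boundedness, only finitely many horizontal prime divisors have coefficient at least $\eta/8$ in some member. Let $\Gamma$ be their sum, and remove them from all members. Then add multiples of a fixed divisor, of degree one on the fibers and with coefficients at most $\eta/8$, to make all degrees on the fibers equal to one. This gives data $\cP,\Gamma$ as in Section 3. It suffices to treat $\cP$ on a model whose boundary contains the pull-back of $\Gamma$.

For a finite subset $\cP_0$, apply Proposition \ref{toric} to $(Y_0,D_0)$ with $\gamma=1/(8n)$. By Lemma \ref{small} and \eqref{loss},
\[
\res_y\vp\leq C_n'\,\eta\,Q^{1/4}=C_n'\sqrt\eta\qquad(\vp\in\cP_0,\ y\in Y).
\]
Choose $\eta$ so that this is at most $\ve/2$.

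The model $(B',D')$ does not depend on $\cP_0$. A selected divisor over $E$ has log discrepancy at most $Q^2(A_B(\ord_E)+s_*\lambda(E)+2)$ over $B\times\PP^1$. As $(Y_0,D_0)$ is log canonical, Proposition \ref{toric} bounds $A_{B\times\PP^1}(\ord_y)$, for $y\in Y$, by a constant $C$ that does not depend on $\cP_0$. Now take for $\cP_0$ an $\ve/(4C)$-net of $\cP$. Then $\res_y\vp\leq\ve$ for all $\vp\in\cP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\cP$ is as in Lemma \ref{divisors}. We first treat $X=(\C^d,0)\times(\PP^1)^k$, by induction on the dimension. In dimension one, let $D$ consist of the finitely many points that have coefficient greater than $\ve$ in some member. In higher dimension, Proposition \ref{step} applies if $k\geq1$.

If $k=0$, choose very general linear coordinates. Each member of $\cP$ is then defined by a Weierstrass polynomial in $x_d$ whose degree is its multiplicity. These polynomials define $\Q$-divisors on $(\C^{d-1},0)\times\PP^1$ that have bounded degree and meet the closed fiber only at the origin. They form an admissible set, because a divisorial valuation whose center contains the origin extends to $\C\{x_1,\dots,x_d\}$ with the same log discrepancy. Apply Proposition \ref{step}, and restrict the model to the germ at the origin.

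For general $X$, Noether normalization shows that the function field of $X$ is finite over that of some $X_1=(\C^d,0)\times(\PP^1)^k$, say of degree $l$. Fix a nonzero section $f_0$ of $H$, replacing $H$ by a power if necessary. Choose a divisor $Z\subset X_1$ such that an open subset of $\{f_0\neq0\}\subset X$ is finite and \'etale over $X_1\setminus Z$. By flattening \cite{RG}, there is an ideal $\mathfrak g$ on $X_1$ such that the normalization, in the function field of $X$, of any model principalizing $\mathfrak g$ dominates $X$.

For $\vp=\frac1m\dv f\in\cP$, with $f$ a section of $H^j$, put
\[
\vp_1=\frac1m\dv\operatorname{Norm}(f/f_0^j)+CZ .
\]
For a fixed large $C$, these divisors are effective and of bounded degree. They are totally bounded. Indeed, $j/m$ is bounded, the value of $w$ on a norm is the sum, with multiplicities, of the values of its extensions $v$, and $A_X(v)\leq C'A_{X_1}(w)$.

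Take a model $(Y_1,D_1)$ of $X_1$ with $\res\leq\ve_1<1$ for $Z$, $\mathfrak g$ and all $\vp_1$. Its normalization $Y_0$ in the function field of $X$ dominates $X$ and is \'etale over $Y_1\setminus D_1$. By Abhyankar's lemma, $Y_0$ with the preimage $D_0$ of $D_1$ is almost toroidal. It is covered locally by taking $l!$-th roots of the boundary coordinates, so its indices are at most $(l!)^n$. Outside $D_0$, the pull-back of $\vp$ is at most that of $\vp_1$. Hence its part not supported on $D_0$ has multiplicity at most $l!\,\ve_1$ on these covers. Proposition \ref{toric} and \eqref{loss} finish the proof when $\ve_1$ is small.
\end{proof}

\section{Singularities of currents and of minimal singular metrics}

\subsection{Lelong numbers of closed positive currents}
For a closed positive $(1,1)$-current $T$, let $\vp_T(\ord_E)$ be the generic Lelong number along $E$ of its pull-back. Demailly's approximation theorem, in the form given in \cite[Section 5]{BFJ}, says that
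\begin{equation}\label{demailly}
v(\cJ(kT))\leq k\,\vp_T(v)\leq v(\cJ(kT))+A(v).
\end{equation}

\begin{proof}[Proof of Theorems \ref{germ} and \ref{relative}]
We may shrink $S$ to a Stein neighborhood of $s$ and treat each connected component of $X$ separately. By \eqref{demailly}, the weights $v(\cJ(kT))/k$ converge to $\vp_T$, so they are totally bounded. For Theorem \ref{germ}, this already means that they are admissible.

In general, let $H$ be relatively very ample, and choose $c$ such that $c\,c_1(H)-\{T\}$ contains a K\"ahler form near the fiber. Nadel vanishing and Castelnuovo--Mumford regularity \cite{D,L} show that
\begin{equation}\label{gg}
K_X\otimes H^{ck+n+1}\otimes\cJ(kT)
\end{equation}
is globally generated along the fiber. So the degrees are bounded.

Theorem \ref{main} gives a model $(Y,D)$ with $\res_y\vp_T\leq\ve/2$ over $s$. Put $N=\sum_{E\subset D}\vp_T(\ord_E)E$. By Siu's theorem, $R=\pi^*T-[N]$ is positive, and $\nu(R,y)=\res_y\vp_T$. By upper semicontinuity and properness, $\nu(R,\cdot)<\ve$ over a neighborhood of $s$.
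\end{proof}

\subsection{Zariski decompositions}
Let $L$ be a big line bundle, and let $\pi^*L=P+N$ be the divisorial Zariski decomposition on a smooth modification \cite{B,N}. The class $P$ is nef if and only if its current with minimal singularities has no positive Lelong number \cite{B}. The next statement therefore says that a Zariski decomposition always exists up to $\ve$.

\begin{corollary}\label{zariski}
Let $L$ be a big line bundle on a compact complex manifold, and let $\ve>0$. On some smooth modification, the positive part of $L$ contains a closed positive current whose Lelong numbers are all less than $\ve$.
\end{corollary}
\begin{proof}
The manifold is Moishezon, so we may assume that it is projective. Apply Theorem \ref{relative}, with $S$ a point, to the curvature current of a minimal singular metric. Its pull-back again has minimal singularities. Removing its whole divisorial part leaves a positive current in the class $P$ that is at most $R$.
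\end{proof}

There is also a local algebraic version, with no finite generation hypothesis.

\begin{corollary}
Let $\fa_\bullet$ be a graded sequence of nonzero ideals of $\C\{x_1,\dots,x_n\}$, and put $v(\fa_\bullet)=\inf_kv(\fa_k)/k$. For every $\ve>0$ there is a model $(Y,D)$ of $(\C^n,0)$ such that
\[
\ord_y(\fa_\bullet)\leq\sum_{y\in E\subset D}\ord_E(\fa_\bullet)+\ve\qquad(y\in Y).
\]
\end{corollary}
\begin{proof}
The asymptotic multiplier ideals of $\fa_\bullet$ satisfy the analogue of \eqref{demailly}, by \cite{JM}. Apply Theorem \ref{main} to them.
\end{proof}

\section{Some examples}

\begin{example}
The residual Lelong numbers cannot in general be made zero. For Nakayama's line bundle, this would give a Zariski decomposition on a modification. The simplest local case is the germ
\[
u=\log(|x_1|^{2\alpha}+|x_2|^2),\qquad\alpha=1-\frac{2\sqrt6}5,
\]
which is the transverse singularity of the last metric computed in \cite{K}. Blowing up the singular point repeatedly performs the Euclidean algorithm on $(\alpha,1)$. The residual Lelong numbers are the successive remainders. They tend to zero and never vanish.
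\end{example}

\begin{example}\label{increase}
In dimension three, the conclusion of Theorem \ref{germ} is not preserved by further modifications. The function $u=\tau\log(|x_1|^2+|x_2|^2)$ on $\C^3$ has Lelong numbers at most $\tau$. Take a smooth toric modification whose fan contains the cone generated by $(k,0,1)$ and $(0,k+1,1)$. The pull-back of $u$ has generic Lelong number zero along both corresponding divisors, and $k\tau$ along their intersection. This is the reason for the bounded denominators in Section 4 and for Proposition \ref{toric}.
\end{example}

\begin{example}\label{cluster}
Guan and Li \cite{GL} constructed plurisubharmonic germs whose jumping numbers have a finite cluster point. Such a germ does not have the same multiplier ideals as any current $T$ on a projective manifold, in any coordinates. Indeed, as in \eqref{gg}, the ideals $\cJ(tT)$ with $t\leq t_0$ are generated by subspaces of one finite-dimensional space of sections, so this decreasing family has only finitely many members. Theorem \ref{germ} applies to these germs.

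Total boundedness, which replaces degree bounds for germs, cannot be weakened to a bound on Lelong numbers. The curves $x_2=x_1^k$, for $k\geq1$, are all smooth, but a model with $\res_y<1$ for all of them would have infinitely many boundary components.
\end{example}

\end{document}
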